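\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{empt}[prop]{}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{prop}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Q}{\mathbb{Q}}
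\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Dm}{\widehat{\D}^{(m)}_{\X,\Q}}
\newcommand{\Em}{\widehat{\E}^{(m)}_{\X,\Q}}
\newcommand{\Ddag}{\D^{\dag}_{\X,\Q}}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\RHom}{\mathbb{R}\mathcal{H}om}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{The codimension-three theorem for holonomic arithmetic $\D$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Caro proved that the characteristic variety of a holonomic arithmetic $\D$-module with Frobenius structure has pure dimension. We show that, on the cotangent space, morphisms of holonomic modules extend across closed cones of codimension two in the characteristic variety, and that the modules themselves extend across codimension three. This holds at every finite level and with Frobenius structures, and both bounds are optimal. In particular, the characteristic variety of an indecomposable holonomic module is connected in codimension one. We also find that, in the presence of a Frobenius structure, every component of multiplicity prime to $p$ is Lagrangian.
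\end{abstract}

\tableofcontents

\section*{Introduction}
Let $\X$ be a smooth formal scheme of relative dimension $d$ over a complete discrete valuation ring of mixed characteristic $(0,p)$ with perfect residue field, and let $X$ be its special fiber. To a coherent $F$-$\Ddag$-module $\NN$, Berthelot attaches a closed cone $\Car(\NN)\subset T^*X$, and $\NN$ is holonomic when this cone has dimension at most $d$ (see \cite[5.2--5.3]{Be3}). Caro's purity theorem \cite[\S2]{Car}, modelled on \cite{Kas}, concerns a coherent $\widehat\D^{(0)}_{\X,\Q}$-module whose sheaves $\sExt^s(-,\widehat\D^{(0)}_{\X,\Q})$ vanish for $s\neq r$. It states that the characteristic variety is purely of codimension $r$. Thus no part of a holonomic module is concentrated on a cone of dimension less than $d$.

On a complex manifold this is the first of three statements. Kashiwara and Kawai showed that morphisms of holonomic microdifferential modules extend across subsets of codimension two in the support \cite[1.2.2]{KK}. Kashiwara and Vilonen proved the codimension-three conjecture: holonomic modules having a lattice extend across subsets of codimension three \cite{KV} (see \cite{Pet} for DQ-modules).

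We prove the arithmetic form of all three statements. \emph{Let $\Omega\subset T^*X$ be a conic open set and $Z\subset\Omega$ a closed cone. The restriction of holonomic modules from $\Omega$ to $\Omega\setminus Z$ is faithful if $\dim Z\le d-1$, fully faithful if $\dim Z\le d-2$, and an equivalence of categories if $\dim Z\le d-3$.}

There are two versions. Theorem \ref{thm-level} deals with modules having a lattice over the ring of microdifferential operators of any level $m$. It needs no Frobenius structure, and it applies more generally to reflexive modules of any codimension $r$, a class which contains the modules of Caro's theorem. Theorem \ref{thm-frob} deals with a microlocal category of modules with Frobenius structure, whose holonomic objects on $T^*X$ are exactly the holonomic $F$-$\Ddag$-modules. Subquotients of log extendable isocrystals show that $d-2$ and $d-3$ cannot be increased (\ref{sharp}).

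For a holonomic $F$-$\Ddag$-module $\NN$ we obtain the following statements, in which microlocalization no longer appears (\ref{coro-frob} and \ref{lagr}).
\begin{enumerate}[(a)]
\item If $\NN$ is indecomposable, then $\Car(\NN)$ is connected in codimension one.
\item For any coherent $F$-$\Ddag$-module $\M$, we have $\sExt^i_{\Ddag}(\M,\NN)=0$ when $i<d-\dim(\Car\M\cap\Car\NN)$.
\item If $\NN$ is only given outside a closed subset $Y\subset X$, and if the closure of $\Car(\NN)$ has dimension at most $d-3$ above $Y$, then $\NN$ extends to $\X$ without any new component. No overconvergence along $Y$ is assumed.
\item A component of $\Car(\NN)$ whose multiplicity is prime to $p$ is Lagrangian.
\end{enumerate}

As in the formal case of \cite{KV}, we reduce the extension problem to reflexive sheaves modulo the deformation parameter. In place of contact transformations we use the large center available in characteristic $p$, together with Grothendieck's finiteness theorem \cite{SGA2}. Microdifferential operators are completed twice, for the order and $p$-adically, so the argument is arranged to be applied twice. A Frobenius structure relates two levels, and there is no map between the corresponding microlocalizations. Abe's idea for this is to introduce intermediate rings \cite{Abe}. We use a variant of it, obtained by blowing up $\D^{(m)}_\X$; we do not compare it with his ring $\E^\dag_{\X,\Q}$. We also need Bernstein's inequality for these localized rings. For completed rings of differential operators see \cite{AW} and \cite{Bod}; our proof is a trace argument in the spirit of \cite{Gab}. Finally, the use of the Brauer class of $\D^{(0)}_X$ in (d) follows \cite{OV} and \cite{Bit}.

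\section*{Conventions and notation}
The base ring is $\V$, with uniformizer $\pi$, fraction field $K$ and residue field $k$. Whenever Frobenius structures occur, an automorphism of $\V$ lifting the Frobenius of $k$ is fixed. The formal scheme $\X$ is separated, quasi-compact and smooth of pure relative dimension $d$, and $X_n$ is its reduction modulo $\pi^n$. A \emph{chart} is an affine open subset with coordinates $t_1,\dots,t_d$. We write $T=T^*X$, with projection $\varpi\colon T\to X$, zero section $T^*_XX$ and fiber coordinates $\xi_i$. The empty set has dimension $-\infty$. Conditions imposed on a sheaf of rings concern both its left and its right modules.

\section{Preliminaries on adic sheaves of rings}

\begin{empt}
In this section the ambient space is either a $k$-variety of pure dimension with its Zariski topology, or $T$ with its \emph{conic topology}, whose closed sets are the closed cones. We fix a basis of affine open sets, called \emph{standard}, which is stable under passage to principal open subsets. In the conic case these are the sets $D(f)$, with $f$ homogeneous over a chart. Sheaves of rings are $\V$-algebras. In the conic case they may be $\Z$-graded. Then modules, generators and maps are homogeneous, and limits are taken degree by degree.
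\begin{enumerate}[(i)]
\item A sheaf of rings $\A$ is \emph{admissible} if the following holds for standard $U'\subset U$. The ring $\A(U)$ is noetherian and $\A(U)\to\A(U')$ is flat. The coherent modules on $U$ are the sheaves $U'\mapsto\A(U')\otimes_{\A(U)}M$ with $M$ finite over $\A(U)$, and they have no higher cohomology on $U$.
\item It is \emph{algebraic} if on each standard $U$ it is the sheaf attached to a finite algebra over a central subring $C$, where $C$ is of finite type over some $\V/\pi^n$ and the (conic) space underlying $\Spec C$ is $U$. Such a sheaf is admissible. We call it \emph{Cohen--Macaulay} if $\A(U)$ is a maximal Cohen--Macaulay $C$-module.
\item A \emph{deformation} is a pair $(\A,\nu)$, where $\nu$ is a central non-zero-divisor such that, with $\A_n:=\A/\nu^n\A$, we have $\A=\varprojlim\A_n$ and $\A_1$ is admissible. A \emph{lattice} in an $\A[1/\nu]$-module is a coherent $\A$-submodule which generates it. A module having a lattice is called \emph{good}.
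\end{enumerate}
We shall often use the following fact. Let $J\ni p$ be an ideal generated by central elements. Then
\begin{equation}\label{central}
a\text{ central modulo }J\quad\Longrightarrow\quad a^{p^n}\text{ central modulo }J^{n+1}.
\end{equation}
Indeed, if $[a,b]\in J^n$, then $[a^p,b]=\sum_i a^i[a,b]a^{p-1-i}\equiv pa^{p-1}[a,b]\equiv0$ modulo $J^{n+1}$.
\end{empt}

\begin{lem}\label{adm}
Let $(\A,\nu)$ be a deformation.
\begin{enumerate}
\item The sheaves $\A$ and $\A_n$ are admissible.
\item If $\A_1$ is algebraic (resp. algebraic and Cohen--Macaulay), so is every $\A_n$. In this case every coherent $\A[1/\nu]$-module on an open set is good, and $\A[1/\nu]$ is admissible.
\end{enumerate}
\end{lem}

\begin{proof}
1) The argument is that of \cite[3.2--3.3]{Be1}. By d\'evissage $\A_n$ is acyclic on a standard $U$. Hence $A=\A(U)$ is complete and $A/\nu^nA=\A_n(U)$. So $A$ is noetherian, and the restriction maps are flat by the local criterion. For $M$ finite over $A$, the presheaf $U'\mapsto\A(U')\otimes_AM$ is an acyclic sheaf. This follows by d\'evissage when a power of $\nu$ kills $M$, and by passing to the limit in general. Conversely, a coherent module $\M$ on $U$ is the limit of the $\M/\nu^n\M$, and the $\nu^n\M/\nu^{n+1}\M$ are acyclic. So generators of $\Gamma(U,\M/\nu\M)$ lift, and the lifts generate $\M$ by Nakayama's lemma. Doing the same with the relations gives a finite presentation on $U$.

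2) Lift algebra generators of $C\subset\A_1(U)$ to $\A_n(U)$. By \eqref{central} with $J=(\pi,\nu)$, their $p^N$-th powers are central for large $N$. They generate a subring $C_n$ having the same space as $C$, over which $\A_n(U)$ is finite. That $\A_n$ is obtained by localization over $C_n$ is checked on the quotients of the $\nu$-adic filtration, and so is the Cohen--Macaulay property.

Lattices exist locally. Let $\LL_1,\LL_2$ be lattices on open sets $U_1,U_2$, and let $j\colon U_1\cap U_2\to U_2$. After scaling, $\nu^c\LL_2\subset\LL_1\subset\LL_2$ on $U_1\cap U_2$. The kernel of $\LL_2/\nu^c\LL_2\to j_*(\LL_2/\LL_1)$ is coherent, because $\A_c$ is algebraic. Its preimage in $\LL_2$ is a lattice which glues with $\LL_1$. We conclude by quasi-compactness.
\end{proof}

\begin{dfn}
Let $\RR$ be admissible, or of the form $\A[1/\nu]$ for a deformation. In the second case we only consider good modules. Fix $r\ge0$. For a coherent module $\NN$ with $\codim\Supp\NN\ge r$, put $\NN^\vee=\sExt^r_\RR(\NN,\RR)$. We consider three conditions on $\RR$, where $U$ runs through the standard open sets.
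\begin{itemize}
\item[(D)] $H^i_W(U,\RR)=0$ for $W\subset U$ closed and $i<\codim W$.
\item[(G)] $\codim\Supp\sExt^s_\RR(\NN,\RR)\ge s$ for all $s$ and all coherent $\NN$ on $U$.
\item[(E)] For any $r$, let $Z\subset U$ be closed of codimension $\ge r+3$, let $j\colon U\setminus Z\to U$, and let $\NN$ be coherent on $U\setminus Z$ with $\codim\Supp\NN\ge r$. Then $j_*\NN^\vee$ is coherent, and $H^1(U\setminus Z,\NN^\vee)$ is finite over $\RR(U)$.
\end{itemize}
\end{dfn}

\begin{lem}\label{hartogs}
Assume {\rm(D)}. Let $\NN$ be coherent with $\codim\Supp\NN\ge r$, and let $W$ be closed. Then $\sExt^s_\RR(\NN,\RR)=0$ for $s<r$, and
\[\HH^i_W(\NN^\vee)=0\quad\text{for } i<\codim W-r\text{ and } i\le1 .\]
The restriction $i\le1$ is unnecessary if $\sExt^s_\RR(\NN,\RR)=0$ for $s>r$.
\end{lem}

\begin{proof}
The complex $\mathcal K=\RHom_\RR(\NN,\RR)$ is locally a complex of finite free modules in degrees $\ge0$. Hence $\HH^i_W(\mathcal K)=0$ for $i<\codim W$. Taking $W=\Supp\NN$ gives the first assertion. The others follow from the exact sequence
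\[\HH^{i+r-1}_W(\tau_{>r}\mathcal K)\to\HH^i_W(\NN^\vee)\to\HH^{i+r}_W(\mathcal K).\qedhere\]
\end{proof}

\begin{lem}\label{base}
An algebraic Cohen--Macaulay sheaf of rings satisfies {\rm(D)} and {\rm(E)}.
\end{lem}

\begin{proof}
In the conic case we may forget the grading and work on the scheme $\Spec C$, since the same \v Cech complexes compute the cohomology for both topologies. Condition (D) is then the Cohen--Macaulay property. In the situation of (E), let $x\in\Supp\NN^\vee$ have codimension $r+c$, and let $z\in Z$ be a specialization of $x$. Lemma \ref{hartogs} gives $\depth\NN^\vee_x\ge\min(2,c)$. Therefore
\[\depth\NN^\vee_x+\dim\OO_{\overline{\{x\}},z}\ \ge\ \min(2,c)+\max(1,3-c)\ \ge\ 3 .\]
By Grothendieck's finiteness theorem \cite[VIII, \S2]{SGA2}, this inequality for all such $x,z$ implies that $j_*\NN^\vee$ and $R^1j_*\NN^\vee$ are coherent.
\end{proof}

\begin{prop}\label{step}
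Let $(\A,\nu)$ be a deformation such that $\A_1$ satisfies {\rm(D)} and every $\A_n$ satisfies {\rm(E)}. Then $\A[1/\nu]$ satisfies {\rm(D)} and {\rm(E)}. More precisely, in the situation of {\rm(E)}, the sheaf $j_*\sExt^r_\A(\LL,\A)$ is a lattice in $j_*\NN^\vee$ for every lattice $\LL$ in $\NN$. If $\A_1$ satisfies {\rm(G)}, so does $\A[1/\nu]$.
\end{prop}

\begin{proof}
A \v Cech complex computing $\mathbb R\Gamma_W(U,\A)$ consists of complete modules without $\nu$-torsion. It is therefore exact in each degree where its reduction modulo $\nu$ is exact. This gives (D). For a lattice $\LL$ we have $\sExt^s_\A(\LL,\A_n)=\sExt^s_{\A_n}(\LL/\nu^n\LL,\A_n)$. So $\sExt^s_\A(\LL,\A)/\nu$ embeds in $\sExt^s_{\A_1}(\LL/\nu\LL,\A_1)$, and Nakayama's lemma gives (G).

We turn to (E). Put $A=\A(U)$, $U^\circ=U\setminus Z$, and
\[\M=\sExt^r_\A(\LL,\A),\qquad\M_n=\M/\nu^n\M,\qquad\PP_n=\sExt^r_{\A_n}(\LL/\nu^n\LL,\A_n).\]
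By hypothesis $j_*\PP_n$ is coherent and $H^1(U^\circ,\PP_n)$ is finite over $A$. Each $\A_n$ satisfies (D) by d\'evissage. So Lemma \ref{hartogs} shows that $\M$ has no $\nu$-torsion, and we have exact sequences
\[0\to\M_n\to\PP_n\to\sExt^{r+1}_\A(\LL,\A)[\nu^n]\to0 .\]
The transition maps induce multiplication by $\nu$ on the last term. By noetherianity, one power $\nu^c$ kills this term for all $n$. Thus multiplication by $\nu^c$ on $\M_n$ factors through $\PP_n$, and the transition map $\PP_{n+c}\to\PP_n$ factors through $\M_n$.

Let $C^\bullet$ be the \v Cech complex of $\M$ for a finite covering of $U^\circ$ by principal open subsets of $U$, and let $H^i$ be its cohomology. Its terms are complete and without $\nu$-torsion, and we have exact sequences
\begin{equation}\label{uct}
0\to H^i/\nu^nH^i\to H^i(U^\circ,\M_n)\to H^{i+1}[\nu^n]\to0 .
\end{equation}

1) \emph{$H^0$ and $\nu^cH^1$ are finite over $A$.} The module $H^0$ is complete and $H^0/\nu H^0\subset\Gamma(U^\circ,\PP_1)$, so $H^0$ is finite. Next, $\nu^cH^1/\nu^{c+1}H^1$ lies in $\nu^cH^1(U^\circ,\M_{c+1})$, hence in the image of $H^1(U^\circ,\PP_{c+1})$. It is therefore finite. So there are finitely many cocycles $z_i$ such that every $1$-cocycle $z$ satisfies
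\[\nu^cz=\textstyle\nu^c\sum_i z_ia_i+\nu^{c+1}z'+db\]
for some $a_i\in A$, some cocycle $z'$ and some $b\in C^0$. We apply this to $z'$ and iterate. The resulting series converge in $A$ and in $C^0$. Hence the classes of the $\nu^cz_i$ generate $\nu^cH^1$. In particular $H^1[1/\nu]$ is finite over $A[1/\nu]$, and some power $\nu^e$ kills the $\nu$-power torsion of $H^1$.

2) \emph{$j_*\M$ is coherent.} The transition map $H^1[\nu^{e+1}]\to H^1[\nu]$ is zero. By \eqref{uct}, the image of $\Gamma(U^\circ,\M_{e+1})$ in $\Gamma(U^\circ,\M_1)$ is then $H^0/\nu H^0$. It follows that
\begin{equation}\label{image}
H^0/\nu H^0=\mathrm{Im}\bigl(\Gamma(U^\circ,\PP_n)\to\Gamma(U^\circ,\PP_1)\bigr)\qquad\text{for }n>e+c .
\end{equation}
The same holds, for $n$ large, on any standard $U'\subset U$. The right side of \eqref{image} commutes with the flat base change $A\to\A(U')$, because the $j_*\PP_n$ are coherent. So the map $H^0\otimes_A\A(U')\to\Gamma(U'\setminus Z,\M)$ is bijective modulo $\nu$. Both modules are complete and without $\nu$-torsion, hence the map is bijective.
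\end{proof}

\begin{dfn}\label{dfn-refl}
Assume (D). If $\codim\Supp\M\ge r$, the map $\M^\vee[-r]\to\RHom_\RR(\M,\RR)$ induces a map $\M\to\M^{\vee\vee}$. We say that $\M$ is \emph{$r$-reflexive} if $\codim\Supp\M\ge r$ and this map is bijective. We say that $\M$ is \emph{Cohen--Macaulay of codimension $r$} if $\sExt^s_\RR(\M,\RR)=0$ for $s\neq r$. When the ambient space has dimension $2d$, we say that $\M$ is \emph{holonomic} if $\dim\Supp\M\le d$, and we consider a fourth condition:
\begin{itemize}
\item[(B)] The support of a non-zero coherent module on an open set has dimension $\ge d$.
\end{itemize}
\end{dfn}

\begin{prop}\label{abstract}
Let $\RR=\A[1/\nu]$, where $(\A,\nu)$ satisfies all the hypotheses of \ref{step}, including {\rm(G)}.
\begin{enumerate}
\item A Cohen--Macaulay module $\M$ of codimension $r$ is $r$-reflexive, and $\HH^i_W(\M)=0$ for $i<\codim W-r$.
\item The support of an $r$-reflexive module is purely of codimension $r$.
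\item Let $Z$ be closed in an open set $\Omega$. The restriction of $r$-reflexive modules from $\Omega$ to $\Omega\setminus Z$ is faithful if $\codim Z\ge r+1$, fully faithful if $\codim Z\ge r+2$, and an equivalence if $\codim Z\ge r+3$.
\item Under {\rm(B)}, the properties ``holonomic'', ``$d$-reflexive'' and ``Cohen--Macaulay of codimension $d$'' are equivalent.
\end{enumerate}
\end{prop}

\begin{proof}
By (G), the noetherian rings $\RR(U)$ have finite injective dimension on both sides. So $\RHom_\RR(-,\RR)$ is a duality on coherent complexes. If $\M$ is Cohen--Macaulay of codimension $r$, then so is $\sExt^r_\RR(\M,\RR)$, and each of these modules is the dual of the other. By (G) their supports have codimension $\ge r$. Now 1 follows from Lemma \ref{hartogs}.

Let $j\colon\Omega\setminus Z\to\Omega$, and let $\M$ be $r$-reflexive on $\Omega$. By Lemma \ref{hartogs}, the map $\M\to j_*j^{-1}\M$ is injective if $\codim Z\ge r+1$, and bijective if $\codim Z\ge r+2$. This gives the first two assertions of 3. It also gives 2, since near the generic point of a component of its support $\M$ is supported on that component.

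Suppose that $\codim Z\ge r+3$ and that $\M$ is $r$-reflexive on $\Omega\setminus Z$. By \ref{step} applied to $\NN=\M^\vee$, the module $\M'=j_*\M$ is good. Its support has codimension $\ge r$. By Lemma \ref{hartogs}, $\M'^{\vee\vee}=j_*(\M^{\vee\vee})=\M'$. This proves 3.

If $\M$ is holonomic, then $\sExt^s_\RR(\M,\RR)$ vanishes for $s<d$ by Lemma \ref{hartogs}, and for $s>d$ by (G) and (B). Together with 1, this gives 4.
\end{proof}

The next lemma will give (B) for all the rings of this paper.

\begin{lem}\label{trace}
Let $A$ be a flat $\V$-algebra such that $A/\pi A$ is finite over a central noetherian subring $C$. Let $t_1,\dots,t_d$ be commuting elements of $A$. Let $P\subset A$ be a commutative subring, stable under the maps $[-,t_i]$ and containing elements $\partial_i$ with $[\partial_i,t_j]=\delta_{ij}$. Assume that, for some power $q$ of $p$, the classes of the $t_i^q$ lie in $C$.

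Let $M$ be a finite $A$-module without $\pi$-torsion, $\p$ a minimal prime of $\Supp_C(M/\pi M)$, and $\kappa$ its residue field. Assume that $\kappa$ is generated over $\kappa^p$ by the $t_i^q$ and by a finite set $G\subset P$ whose classes lie in $C$. Then $[\kappa:\kappa^p]\ge p^d$.
\end{lem}

\begin{proof}
Suppose that $[\kappa:\kappa^p]<p^d$.

1) For a subfield $E\subset\kappa$, the degrees $[\kappa^{p^N}E:\kappa^{p^{N+1}}E]$ do not increase with $N$, as one sees by raising a basis to the $p$-th power. So $\log_p[\kappa:\kappa^{p^N}E]=e(E)N+O(1)$ for an integer $e(E)\ge0$. Let $E^\natural$ be the field of those $a\in\kappa$ for which some $a^{p^c}$ lies in $\bigcap_N\kappa^{p^N}E$. Adjoining finitely many elements of $E^\natural$ does not change $e(E)$, while adjoining an element outside $E^\natural$ lowers it. Hence, if $e(E)>0$, some $t_i^q$ or some $g\in G$ lies outside $E^\natural$.

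Start with $E=\mathbb F_p$, so that $e(E)<d$. As long as some $t_i^q$ lies outside $E^\natural$, adjoin it. After that, as long as $e(E)>0$, choose $g\in G$ outside $E^\natural$ and an index $i$ not yet used, and adjoin $t_i^q+g^q$. Each step lowers $e(E)$, so there are $l<d$ steps. After renumbering, we get $g_1,\dots,g_l\in G\cup\{0\}$ such that $[\kappa:\kappa^{p^N}E]$ is bounded in $N$, where $E=\mathbb F_p(t_1^q+g_1^q,\dots,t_l^q+g_l^q)$.

2) Put $\varphi=\sum_{i\le l}\partial_ig_i\in P$ and $x_i=t_i+[\varphi,t_i]$ for $1\le i\le d$. The $x_i$ commute, since $P$ is commutative and $[[\varphi,t_i],t_j]$ is symmetric in $i,j$. Moreover $[\partial_i,x_j]=\delta_{ij}$. The $g_i$ are central modulo $\pi$. So for $i\le l$ we have $x_i\equiv t_i+g_i$ and $x_i^q\equiv t_i^q+g_i^q$ modulo $\pi$.

3) Fix $n\ge1$. Let $C'\subset A/p^nA$ be the subring generated by $x_1^q,\dots,x_l^q$ and by the central elements whose class modulo $\pi$ lies in $C$. It is commutative, and it commutes with $x_d$ and $\partial_d$. The map $C'\to C$ has nilpotent kernel, and by \eqref{central} its image contains $C^{p^N}$ for some $N$. Let $\p'$ be the preimage of $\p$ and $\kappa'$ its residue field. Then $\kappa'\supset\kappa^{p^N}E$ and $(M/\pi M)_{\p'}=(M/\pi M)_\p$.

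Thus $M'=(M/p^nM)_{\p'}$ has finite length, and $C'_{\p'}$ acts on it through an artinian local ring. By Cohen's theorem, this ring receives a map from a Cohen ring $W$ of $\kappa'$ which lifts the identity of $\kappa'$. As $M'$ is flat over $\Z/p^n$, it is free over $W/p^nW$, of rank
\[\rho=[\kappa:\kappa']\cdot v_\pi(p)\cdot\mathrm{length}_{C_\p}(M/\pi M)_\p .\]
This integer is positive and bounded independently of $n$. But $x_d$ and $\partial_d$ act $W$-linearly on $M'$, and taking the trace of $[\partial_d,x_d]=1$ shows that $p^n$ divides $\rho$. This is absurd for large $n$.
\end{proof}

\section{Purity and extension for modules of finite level}

\begin{empt}[Operators of level $m$]\label{levelm}
Fix $m\ge0$ and put $q=p^{m+1}$. On a chart, let $D$ be the ring of sections of $\D^{(m)}_\X$, let $\overline D=D/\pi D$, and put $\eta_i=p!\,\partial_i^{[q]}$. We use the following facts from \cite[2.2]{Be1}, \cite[5.2]{Be3} and \cite[\S3]{GLQ}. Multiplication gives an isomorphism
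\begin{equation}\label{pbw}
D=H\otimes_\V\V[\eta_1,\dots,\eta_d],\qquad H=\bigoplus_{0\le a_i<q}\OO_\X\,\underline\partial^{[\underline a]}.
\end{equation}
The map $\psi_m\colon\OO_T\to\overline D$ given by $a\mapsto a^q$ on $\OO_X$ and $\xi_i\mapsto\eta_i$ is an isomorphism onto the center, and it does not depend on the coordinates. For the order filtration, $\gr(D/\pi^nD)$ is commutative and finite free over $\OO_{X_n}[\eta]$, hence Cohen--Macaulay. The ring $\gr\overline D$ is a local complete intersection, hence Gorenstein. We identify the spectra of these rings with $T$ through $\psi_m$.
\end{empt}

\begin{empt}[Microdifferential operators]
Let $\E_n$ be the microlocalization of the filtered ring $\D^{(m)}_{X_n}$ (see \cite[A.3]{Lau} and \cite[\S\S1--2]{Abe}), viewed as a sheaf on $T$ for the conic topology. Its sections over $D(f)$ form a complete filtered ring with graded ring $\gr(D/\pi^nD)[1/f]$. The sheaf $\widehat\E^{(m)}_\X=\varprojlim\E_n$ is flat over $\V$, and its reduction modulo $\pi^n$ is $\E_n$. For $m=0$, its sections are the rings $\widehat D_{[f]}$ of \cite{Car}. For a coherent $\Dm$-module $\NN$ we have, by \cite[2.13]{Abe},
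\begin{equation}\label{suppE}
\Supp\bigl(\Em\otimes\varpi^{-1}\NN\bigr)=\Car^{(m)}(\NN).
\end{equation}
\end{empt}

\begin{prop}\label{E-ok}
The pair $(\widehat\E^{(m)}_\X,\pi)$ is a deformation satisfying the hypotheses of \ref{abstract}, and $\Em$ satisfies {\rm(B)}.
\end{prop}

\begin{proof}
Let $\A=\bigoplus_iF_i\E_n\,\hbar^i$ be the Rees sheaf of $\E_n$. Then $(\A,\hbar)$ is a graded deformation, and $\A/\hbar\A=\gr\E_n$ is algebraic and Cohen--Macaulay. For $n=1$ it is Gorenstein, so it satisfies (G). Graded modules over $\A[1/\hbar]=\E_n[\hbar^{\pm1}]$ are the same as $\E_n$-modules. By \ref{adm}, \ref{base} and \ref{step}, every $\E_n$ is admissible and satisfies (D) and (E), and $\E_1$ satisfies (G). This is the first assertion.

Suppose that (B) fails. Then on some $U=D(f)$ there is a non-zero lattice whose support has dimension $<d$. Let $M$ be its module of sections and $A=\widehat\E^{(m)}_\X(U)$. Let $C$ be the completion of $\OO_T(U)$ for the filtration by degree. Through $\psi_m$ it is a central noetherian subring of $A/\pi A$, over which this ring is finite. Let $P$ be the ring of constant coefficient operators in $D$. Since $\OO_T(U)$ is spanned over its $p$-th powers by finitely many monomials in $t$ and $\xi$, we have $C=C^p[t_i^q,\eta_i]$. So Lemma \ref{trace} applies to any minimal prime $\p$ of $\Supp_C(M/\pi M)$, with $G=\{\eta_1,\dots,\eta_d\}$.

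The module $C/\p$ embeds in $M/\pi M$, so $\gr(C/\p)$ has dimension $e<d$. If $\deg f=0$, then $C/\p$ is a $k$-algebra of finite type and of dimension $e$. If $\deg f>0$, Noether normalization in degree $0$ makes $\gr(C/\p)$ finite over $k[z_1,\dots,z_{e-1}][f^{\pm1}]$. By completeness, $C/\p$ is then finite over $k[z_1,\dots,z_{e-1}]((1/f))$, a ring spanned by $p^e$ elements over its $p$-th powers. In both cases $[\kappa:\kappa^p]\le p^e$, which contradicts Lemma \ref{trace}.
\end{proof}

\begin{thm}\label{thm-level}
Let $m,r\ge0$, let $\Omega\subset T$ be a conic open set, and let $Z\subset\Omega$ be a closed cone. We consider good $\Em$-modules.
\begin{enumerate}
\item Microlocalization is an equivalence between coherent $\Dm$-modules on $\X$ and good $\Em$-modules on $T$. It commutes with the functors $\sExt^s$ with values in the ring.
\item Cohen--Macaulay modules of codimension $r$ are $r$-reflexive, and the support of an $r$-reflexive module is purely of codimension $r$. The $d$-reflexive modules are exactly the holonomic ones, and they are Cohen--Macaulay.
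\item The restriction of $r$-reflexive modules from $\Omega$ to $\Omega\setminus Z$ is faithful if $\codim Z\ge r+1$, fully faithful if $\codim Z\ge r+2$, and an equivalence if $\codim Z\ge r+3$.
\end{enumerate}
In particular, if $Z\subset T$ is a closed cone with $\dim Z\le d-3$, every good holonomic $\Em$-module on $T\setminus Z$ comes from a unique coherent $\Dm$-module whose characteristic variety has dimension $\le d$.
\end{thm}

\begin{proof}
The preimage in $T$ of a chart is standard, and its ring of sections is the $\pi$-adic completion of $D$. So 1 follows from the admissibility of $\widehat\E^{(m)}_\X$ and from the existence of lattices in coherent $\Dm$-modules \cite[3.4.5]{Be1}. The rest follows from \ref{abstract} and \ref{E-ok}.
\end{proof}

We apply the terms of \ref{dfn-refl} to $\Dm$-modules through this equivalence. By \eqref{suppE}, Caro's theorem is the case of 2 where $m=0$ and the module is Cohen--Macaulay.

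\begin{dfn}
Let $\Lambda\subset T$ be closed and purely of codimension $r$. Call two components adjacent if their intersection has codimension $r+1$. The \emph{blocks} of $\Lambda$ are the unions of the classes of the equivalence relation generated by adjacency. We say that $\Lambda$ is \emph{connected in codimension one} if it has a single block.
\end{dfn}

\begin{coro}\label{coro-level}
Let $\M,\NN$ be coherent $\Dm$-modules.
\begin{enumerate}
\item Suppose that $\NN$ is $r$-reflexive, and let $\Lambda_i$ be the blocks of $\Car^{(m)}(\NN)$. There is a unique decomposition $\NN=\bigoplus\NN_i$ with $\Car^{(m)}(\NN_i)=\Lambda_i$.
\item Suppose that $\NN$ is Cohen--Macaulay of codimension $r$, and put $W=\Car^{(m)}(\M)\cap\Car^{(m)}(\NN)$. Then $\Ext^i_{\Dm}(\M,\NN)=0$ on every chart for $i<\codim W-r$.
\end{enumerate}
\end{coro}

\begin{proof}
Let $\M',\NN'$ be the microlocalizations.

1) The cone $Z=\bigcup_{i\ne j}\Lambda_i\cap\Lambda_j$ has codimension $\ge r+2$. On $T\setminus Z$ the $\Lambda_i$ are disjoint, so $\NN'$ is the direct sum of its parts supported on them. By full faithfulness the projectors extend uniquely to orthogonal idempotents of $\NN$ with sum $1$. The support of the $i$-th summand is pure and agrees with $\Lambda_i$ outside $Z$, so it equals $\Lambda_i$.

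2) Assume that $\X$ is a chart. Using a resolution of $\M$ by finite free modules, we identify $\Ext^i(\M,\NN)$ with $H^i(T,\mathcal K)$, where $\mathcal K=\RHom(\M',\NN')$. This complex is supported on $W$, so the group equals $H^i_W(T,\mathcal K)$. Now $\mathcal K$ is a complex of finite sums of copies of $\NN'$ in degrees $\ge0$, and we apply \ref{abstract}.1.
\end{proof}

\section{Purity and extension for holonomic $F$-$\D$-modules}

From now on $m$ is large enough for Berthelot's Frobenius descent \cite[4.5.4]{Be2} to apply. Coherent $F$-$\Ddag$-modules $\NN$ are then equivalent to coherent $\Dm$-modules $\NN^{(m)}$ endowed with an isomorphism
\begin{equation}\label{descent}
\widehat\D^{(m+1)}_{\X,\Q}\otimes\NN^{(m)}\simeq F^*\NN^{(m)} .
\end{equation}
We have $\NN=\Ddag\otimes\NN^{(m)}$ and $\Car(\NN)=\Car^{(m)}(\NN^{(m)})$ for every such $m$ \cite[5.2.7]{Be3}. We begin by localizing \eqref{descent} on $T$.

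\begin{empt}[Localization over the center]\label{W}
Give $T$ its Zariski topology, and let $f$ be a function on $T$ over a chart. By \eqref{central}, a power of $\psi_m(f)$ lifts to a central element $\tilde f$ of $D/\pi^nD$. The rings $(D/\pi^nD)[1/\tilde f]$ do not depend on the choices and define a sheaf on $T$. Let $\W^{(m)}$ be the limit of these sheaves over $n$. It is a deformation of the algebraic sheaf defined by $\overline D$. Coherent $\W^{(m)}_\Q$-modules on $T$ are the same as coherent $\Dm$-modules on $\X$.

For a coherent $\W^{(m)}$-module $\LL$ on an open set, put $F^*\LL=\varpi^{-1}(F^*\widehat\D^{(m)}_\X)\otimes_{\varpi^{-1}\widehat\D^{(m)}_\X}\LL$. Locally $F^*\LL=\bigoplus_{0\le a_i<p}\underline t^{\underline a}\otimes\LL$. By \cite[2.2.4]{Be2}, $\psi_{m+1}(f)$ acts modulo $\pi$ as $\psi_m(f)$ on each summand. So, locally,
\begin{equation}\label{Fpull}
F^*\LL/\pi F^*\LL\simeq(\LL/\pi\LL)^{\oplus p^d}\quad\text{as }\OO_T\text{-modules}.
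\end{equation}
Consequently the action of $\widehat\D^{(m+1)}_\X$ on $F^*\LL$ extends uniquely to $\W^{(m+1)}$, first modulo each $\pi^n$ and then in the limit. The resulting module is coherent and has the same support as $\LL$.
\end{empt}

\begin{empt}[The blow-up]\label{B}
Put $I=D\cap p\D^{(m+1)}_\X$. This two-sided ideal is generated by $p$ and the $\eta_i$. Its Rees ring $R=\bigoplus_{l\ge0}I^l\tau^l$ does not depend on the coordinates. It is generated over $D$ by the central element $h=p!\,\tau$ and by the $y_i=\eta_i\tau$. For $a\in D$ we have $[y_i,a]=h\,\delta_i(a)$, where $\delta_i=[\partial_i^{[q]},-]$ is a derivation of $D$.

Let $S=\overline D[h,y_1,\dots,y_d]$ be the Ore extension with $h$ central, $[y_i,y_j]=0$ and $[y_i,a]=h\delta_i(a)$. By \eqref{pbw}, $R$ is the tensor product of $H$ with the Rees ring of the regular sequence $(p!,\eta_1,\dots,\eta_d)$ of $\V[\eta]$. Hence
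\begin{equation}\label{Rbar}
\overline R:=R/\pi R=S/(h\eta_i,\ \eta_iy_j-\eta_jy_i)=(H/\pi H)\otimes_kk[\eta,h,y]/(h\eta_i,\ \eta_iy_j-\eta_jy_i).
\end{equation}
For $a\in\OO_X$, the derivation $\delta_i$ kills $a^{pq}$, which is the $p$-th power of a central element of $\overline D$. The derivation $\delta_i^p$ of $\overline D$ also kills the $t_j$ and the constant coefficient operators, so it is zero. Thus $a^{pq}$, $\eta_i$, $h$ and $y_i^p$ are central in $S$. Let
\[B=\Proj\ \OO_T[h',y'_1,\dots,y'_d]/(h'\xi_i,\ \xi_iy'_j-\xi_jy'_i).\]
Its homogeneous ring maps to the center of $\overline R$ by $a\mapsto a^{pq}$, $\xi_i\mapsto\eta_i^p$, $h'\mapsto h^p$, $y'_i\mapsto y_i^p$, and $\overline R$ is finite over it. We localize $R/\pi^nR$ at central homogeneous lifts as in \ref{W}, take the part of degree $pl$, and pass to the limit over $n$. This defines sheaves $\B(l)$ on $B$ for $l\in\Z$. The sheaf of rings $\B=\B(0)$ is a deformation of an algebraic sheaf $\B_1$. Each $\B(l)$ is an invertible bimodule, with reduction $\B_1\otimes\OO_B(l)$.

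The variety $B$ is the union of two smooth varieties of dimension $2d$. One is $\widetilde T=\{h'=0\}$, the blow-up of $T$ along $T^*_XX$. The other is $\overline T=\{\xi=0\}$, the projective completion of $T$. They meet along $\Delta=\mathbb P(T)$. Let $\sigma\colon B\to T$ be the projection and $\iota\colon T=\overline T\setminus\Delta\to B$ the open immersion.
\begin{enumerate}[(i)]
\item On $\widetilde T\setminus\Delta=T\setminus T^*_XX$ the ideal $I$ is trivial. There $\B=\W^{(m)}$, and a function $f$ acts on $\B_1$ by $\psi_m(f^p)$.
\item By \eqref{pbw}, the part of degree $0$ of $R[1/h]$ is $H\otimes\V[\partial_1^{[q]},\dots,\partial_d^{[q]}]$, which is the ring of operators of level $m+1$. So $\iota^{-1}\B=\W^{(m+1)}$. There $f$ acts by $\psi_{m+1}(f)$, because $(\partial_i^{[q]})^p=c\cdot p!\,\partial_i^{[pq]}$ with $c\equiv1\bmod p$.
\end{enumerate}
These descriptions do not involve coordinates, and the constructions glue over $\X$. We have a ring homomorphism $\sigma^{-1}\W^{(m)}\to\B$, and we write $\sigma^*$ for the corresponding inverse image.

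Put $\gamma=(p!)^p$. Multiplication by $h^p$ and by $\tau^{-p}$ define bimodule maps
\[\alpha\colon\B(l-1)\to\B(l),\qquad\beta\colon\B(l+1)\to\B(l),\qquad\alpha\beta=\beta\alpha=\gamma .\]
Modulo $\pi$, they are given by sections of $\OO_B(1)$ and $\OO_B(-1)$. The first vanishes on $\widetilde T$ and cuts out $\Delta$ on $\overline T$. The second vanishes on $\overline T$ and cuts out $\Delta$ on $\widetilde T$. If $\LL$ is a lattice in a $\B_\Q$-module $\M$, we use $\beta$ to view $\LL(l)=\B(l)\otimes_\B\LL$ as another lattice in $\M$. Then $\beta$ is an inclusion and $\alpha$ is multiplication by $\gamma$.
\end{empt}

\begin{prop}\label{B-ok}
The deformations $(\W^{(m)},\pi)$ and $(\B,\pi)$ satisfy the hypotheses of \ref{abstract}. All coherent modules over $\W^{(m)}_\Q$ or $\B_\Q$ are good, and both sheaves satisfy {\rm(B)}.
\end{prop}

\begin{proof}
The ring $\overline D$ is locally free over its center. By \ref{B}(ii) and by symmetry, it is enough to study $\B$ on $U=\{y'_1\neq0\}$. There \eqref{Rbar} gives
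\[\B_1(U)=(H/\pi H)\otimes_kk[\eta_1,v,u_2,\dots,u_d]/(\eta_1v),\qquad v=hy_1^{-1},\quad u_i=y_iy_1^{-1},\]
which is a maximal Cohen--Macaulay $\OO_B(U)$-module. By \ref{adm} and \ref{base}, only (G) and (B) remain.

Let $S'$ be either $\overline D$ or $S$, filtered by the order, with $h$ of order $0$ and $y_i$ of order $q$. Then $\gr S'$ is commutative and Gorenstein, of dimension $2d$ or $3d+1$ respectively. Let $N$ be a finite $S'$-module. For suitable good filtrations, $\gr\Ext^s_{S'}(N,S')$ is a subquotient of $\Ext^s_{\gr S'}(\gr N,\gr S')$ (see \cite[\S1]{Car}). Passing to $\gr$ preserves the dimension of the support over the central subring. Hence
\begin{equation}\label{dimext}
\dim\Ext^s_{S'}(N,S')\le\dim\gr S'-s .
\end{equation}
For $S'=\overline D$ this is (G).

The ring $\overline R[1/y_1^p]$ is the quotient of $S[1/y_1^p]$ by the $d$ elements $h\eta_1$ and $\eta_i-\eta_1u_i$ ($i\ge2$). The first is central, and the others are central modulo the first. They form a regular sequence, because $S$ is free over $k[\eta,h,y]$. By Rees's change of rings lemma, $\Ext^s$ with values in the ring over $\overline R[1/y_1^p]$ equals $\Ext^{s+d}$ with values in the ring over $S[1/y_1^p]$. By \eqref{dimext} it has dimension $\le2d+1-s$. Finally $\overline R[1/y_1^p]=\bigoplus_l\B_1(U)y_1^l$ is free over $\B_1(U)$, and this base change raises dimensions by one. This proves (G) for $\B_1$.

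For (B) we apply Lemma \ref{trace}, with $C$ the ring of functions on a standard open set. Then $\log_p[\kappa:\kappa^p]$ is the dimension of the chosen component of the support. For $\W^{(m)}$ we take $P$ and $G$ as in \ref{E-ok}. For $\B$ on $U$, the relation $\eta_1v=p!$ makes $\partial_1$ invertible in $\B_\Q$. We take for $P$ the ring of sections of $\B$ which are images of elements of $K[\partial_1^{\pm1},\partial_2,\dots,\partial_d]$. We take $G=\{\eta_1^p,v^p,u_2^p,\dots,u_d^p\}$, and $pq$ in place of $q$.
\end{proof}

The next lemma is the analogue of the invariance of the generic fiber under an admissible blow-up.

\begin{lem}\label{kiehl}
For $\Omega\subset T$ open, $\sigma^*$ and $\sigma_*$ are quasi-inverse equivalences between coherent $\W^{(m)}_\Q$-modules on $\Omega$ and coherent $\B_\Q$-modules on $\sigma^{-1}(\Omega)$. They preserve holonomicity.
\end{lem}

\begin{proof}
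We may assume that $\Omega$ is standard. Put $B'=\sigma^{-1}(\Omega)$, which is projective over $\Omega$. For $l\gg0$, Serre's theorems identify $\mathbb R\Gamma(B',\B(l)/\pi)$ with the localization of $I^{pl}/\pi I^{pl}$ on $\Omega$. So $\Gamma(B',\B(l))$ is the completed localization of $I^{pl}$. Since $\gamma^lD\subset I^{pl}\subset D$, we get $\Gamma(B',\B_\Q)=\W^{(m)}_\Q(\Omega)$.

Let $\LL$ be a lattice in a coherent $\B_\Q$-module $\M$ on $B'$. For $l\gg0$, the sheaf $\LL(l)/\pi$ is generated by finitely many sections and has no higher cohomology. By completeness the same holds for $\LL(l)$. Moreover
\begin{equation}\label{pushlattice}
\Gamma(B',\LL(l))\text{ is a lattice in }\Gamma(B',\M),\text{ with reduction }\Gamma(B',\LL(l)/\pi).
\end{equation}
Thus $\Gamma(B',-)$ is exact on coherent $\B_\Q$-modules, and each of them has a presentation by finite free modules on $B'$. The two adjunction maps are bijective on free modules, hence in general.

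The same argument applies to right modules. So $\sigma^*$ is exact and faithful on both sides, and it commutes with the functors $\sExt^s$ with values in the ring. The last assertion follows from \ref{abstract}.4.
\end{proof}

\begin{dfn}\label{dfn-F}
For a conic subset $\Lambda\subset T$, let $\Lambda^B\subset B$ be the union of $\iota(\Lambda)$, of $\mathbb P(\Lambda)\subset\Delta$, and of $\Lambda\setminus T^*_XX\subset\widetilde T\setminus\Delta$. This operation commutes with unions, intersections and complements. It sends a closed cone to a closed set of the same dimension. If $\Omega$ is a conic open set, then $\sigma^{-1}(\Omega)\subset\Omega^B$, because $\Omega$ contains each fiber of $\varpi$ whose origin it contains.

For a coherent $\B_\Q$-module $\M$ on $\Omega^B$, put $\M^{(m)}=\sigma_*(\M|\sigma^{-1}\Omega)$ and $\M^{(m+1)}=\iota^{-1}\M$. These are coherent modules on $\Omega$, over $\W^{(m)}_\Q$ and $\W^{(m+1)}_\Q$ respectively. A \emph{microlocal $F$-module on $\Omega$} is such an $\M$ together with an isomorphism
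\[\phi\colon\M^{(m+1)}\simeq F^*\M^{(m)} .\]
It is \emph{holonomic} if $\dim\Supp\M\le d$. These objects can be restricted to conic open subsets and glued along them.

For $\Omega=T$, Lemma \ref{kiehl} shows that $(\M,\phi)$ amounts to a coherent $\Dm$-module with an isomorphism \eqref{descent}. We thus get an equivalence $\mu$ from coherent $F$-$\Ddag$-modules to microlocal $F$-modules on $T$.
\end{dfn}

\begin{thm}\label{thm-frob}
The functor $\mu$ identifies holonomic $F$-$\Ddag$-modules with holonomic microlocal $F$-modules on $T$. Let $\Omega\subset T$ be a conic open set and $Z\subset\Omega$ a closed cone. The restriction of holonomic microlocal $F$-modules from $\Omega$ to $\Omega\setminus Z$ is
\begin{enumerate}
\item faithful if $\dim Z\le d-1$;
\item fully faithful if $\dim Z\le d-2$;
\item an equivalence of categories if $\dim Z\le d-3$.
\end{enumerate}
\end{thm}

\begin{proof}
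By \ref{thm-level} and \eqref{suppE}, $\NN$ is holonomic if and only if $\NN^{(m)}$ is Cohen--Macaulay of codimension $d$. By \ref{B-ok}, \ref{abstract}.4 and \ref{kiehl}, this holds if and only if $\mu(\NN)$ is holonomic.

By \ref{B-ok} and \ref{abstract}, the three assertions hold for holonomic $\B_\Q$-modules and $Z^B\subset\Omega^B$. They also hold for holonomic $\W^{(m+1)}_\Q$-modules and $Z\subset\Omega$. If $\M$ is holonomic on $\Omega^B$, then $\M^{(m+1)}$ and $F^*\M^{(m)}$ are holonomic on $\Omega$, by \ref{kiehl} and \ref{W}.

Assertion 1 is now clear. In 2, a morphism extends to $\Omega^B$, and the extension commutes with $\phi$ by faithfulness for $\W^{(m+1)}_\Q$. In 3, the $\B_\Q$-module extends to a holonomic module on $\Omega^B$. Then $\phi$ and $\phi^{-1}$ extend to $\Omega$ by full faithfulness for $\W^{(m+1)}_\Q$.
\end{proof}

To apply this theorem we must locate the support of $\mu(\NN)$. For curves and for Abe's rings, results of this kind are proved in \cite[\S7]{Abe} and \cite[\S1]{AM}.

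\begin{prop}\label{support}
Let $\NN$ be a holonomic $F$-$\Ddag$-module and $\M=\mu(\NN)$. Then $\Supp\M^{(m)}=\Car(\NN)$ and $\Supp\M=\Car(\NN)^B$.
\end{prop}

\begin{proof}
We work on a chart. Both supports are purely of dimension $d$, by \ref{abstract}.2. The \emph{cycle} of a holonomic module is the $d$-dimensional cycle of the reduction of a lattice, with lengths taken over $\OO_T$ or $\OO_B$. It does not depend on the lattice. Indeed, it suffices to compare lattices with $\pi\LL\subset\LL'\subset\LL$, and both reductions are then built from $\LL/\LL'$ and $\LL'/\pi\LL$.

Let $z=\sum n_i[S_i]$ be the cycle of $\M^{(m)}$. Let $\overline z$ be its closure in $\overline T$ and $\tilde z$ its strict transform in $\widetilde T$. By \ref{B}(i), \ref{B}(ii), \eqref{Fpull} and the isomorphism $\phi$, the cycle of $\M$ is
\begin{equation}\label{cycle}
p^d\,\tilde z+p^d\,\overline z+z_\Delta ,
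\end{equation}
where $z_\Delta$ is effective and supported in $\Delta$. The first factor $p^d$ is $[k(S_i):k(S_i)^p]$, and the second comes from \eqref{Fpull}.

Call \emph{bad} the components of $z_\Delta$ and the $S_i$ which are not cones. We claim that there are none. Otherwise, among the images in $X$ of their generic points, choose a point $x$ of least codimension $c$. Fix a lattice $\LL$ in $\M$.

1) Suppose that $c=0$. We compare degrees over $k(x)$. By \eqref{pushlattice}, the cycle \eqref{cycle} has degree $p^d\deg z$; the factor $p^d$ appears because $\OO_X$ acts by $a^{pq}$ on $B$ and by $a^q$ on $T$. As $\deg\overline z=\deg z$, the cycles $\tilde z$ and $z_\Delta$ vanish over $x$. So there is no bad component over $x$, a contradiction.

2) Suppose that $c\ge1$, and restrict everything above $\Spec\OO_{X,x}$. Every remaining bad component lies over $x$ and has dimension $c$ over $k(x)$. The components of $\Sigma=\Delta\cap\Supp\M$ which do not lie over $x$ are of the form $\mathbb P(S_i)$, with $S_i$ a cone. They meet the fiber over $x$ in dimension $\le c-2$ over $k(x)$.

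Let $\G$ be a coherent $\OO_B$-module supported in $\Sigma$. Consider the Hilbert polynomial, for $\OO_B(1)$ and lengths over $\OO_{X,x}$, of the largest subsheaf of $\G$ supported over $x$. Let $\lambda(\G)$ be $(c-1)!$ times its coefficient of degree $c-1$. Taking this subsheaf is exact outside a set of dimension $\le c-2$, so $\lambda$ is additive. It extends by d\'evissage to coherent $\B$-modules supported in $\Sigma$ and killed by a power of $\pi$. For $\G$ supported in $\overline T\cap\Supp\M$, respectively in $\widetilde T\cap\Supp\M$, put
\[\overline\lambda(\G)=\lambda(\coker\alpha)-\lambda(\ker\alpha),\qquad\tilde\lambda(\G)=\lambda(\coker\beta)-\lambda(\ker\beta),\]
where $\alpha\colon\G(-1)\to\G$ and $\beta\colon\G(1)\to\G$. These functions are additive by the snake lemma.

We evaluate them on a torsion-free sheaf of rank one on an integral subscheme $V$. If $V\subset\Delta$, the maps are zero and we get a first difference of the Hilbert polynomial. If $V\not\subset\Delta$, the relevant map is injective and we get the degree of the part of the divisor $V\cap\Delta$ which lies over $x$. So both functions vanish unless $V$ is a component of $\Supp\M$ lying over $x$. For such a component we find, with degrees over $k(x)$:
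\begin{itemize}
\item if $V\subset\Delta$, then $\overline\lambda=\deg V$ and $\tilde\lambda=-\deg V$;
\item if $V$ is the closure of $S_i$, then $\overline\lambda$ is the degree of the affine variety $S_{i,x}\subset T^*_xX$;
\item if $V$ is the strict transform of $S_i$, then $\tilde\lambda$ is the multiplicity of $S_{i,x}$ at the origin.
\end{itemize}

Now take $\G=\LL/\LL(1)$, which is supported in $\overline T$, and $\G'=\LL/\gamma\LL(-1)$, which is supported in $\widetilde T$. The maps $\alpha\colon\G(-1)\to\G$ and $\beta\colon\G'(1)\to\G'$ have the same cokernel $\LL/(\LL(1)+\gamma\LL(-1))$. Both kernels are isomorphic to $(\LL(1)\cap\gamma\LL(-1))/\gamma\LL$. Hence $\overline\lambda(\G)=\tilde\lambda(\G')$. By the exact sequence $0\to\G'(1)\to\LL/\gamma\LL\to\G\to0$, the cycles of $\G$ and $\G'$ add up to $v_\pi(\gamma)$ times \eqref{cycle}. We obtain
\[p^d\sum_{S_i\text{ over }x}n_i\,(\deg S_{i,x}-\mult_0S_{i,x})+\deg z_{\Delta,x}=0 .\]
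Projection from the origin shows that $\deg S_{i,x}\ge\mult_0S_{i,x}$, with equality only if $S_{i,x}$ is a cone. So every term is non-negative, and a bad component over $x$ gives a positive term. This contradiction proves the claim.

3) Thus $\Lambda=\Supp\M^{(m)}$ is a cone and $\Supp\M=\Lambda^B$. Let $\overline N$ be the reduction of a lattice in $\NN^{(m)}$. Its support over the center is $\Lambda$, and a good filtration of $\overline N$ is also good over the center. So the support of $\gr\overline N$ is defined by the leading forms of the ideal of $\Lambda$. This ideal is homogeneous, hence $\Car(\NN)=\Lambda$.
\end{proof}

\begin{coro}\label{coro-frob}
\begin{enumerate}
\item Let $\NN$ be a holonomic $F$-$\Ddag$-module, and let $\Lambda_i$ be the blocks of $\Car(\NN)$. There is a unique decomposition $\NN=\bigoplus\NN_i$ into $F$-$\Ddag$-modules with $\Car(\NN_i)=\Lambda_i$. In particular, if $\NN$ is indecomposable, then $\Car(\NN)$ is connected in codimension one.
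\item If moreover $\M$ is a coherent $F$-$\Ddag$-module, then
\[\sExt^i_{\Ddag}(\M,\NN)=0\quad\text{for } i<d-\dim(\Car\M\cap\Car\NN).\]
\item Let $Y\subset X$ be closed, let $\NN$ be a holonomic $F$-$\D^\dag$-module on $\X\setminus Y$, and let $\Lambda$ be the closure of $\Car(\NN)$ in $T$. If $\dim(\Lambda\cap\varpi^{-1}Y)\le d-3$, then $\NN$ extends uniquely to a holonomic $F$-$\Ddag$-module with characteristic variety $\Lambda$.
\end{enumerate}
\end{coro}

\begin{proof}
1) Put $Z=\bigcup_{i\ne j}\Lambda_i\cap\Lambda_j$, so that $\dim Z\le d-2$. By \ref{support}, on $(T\setminus Z)^B$ the module $\mu(\NN)$ is the direct sum of its parts $\M_i$ supported on the $\Lambda_i^B$. Since $\sigma(\Lambda_i^B)\subset\Lambda_i$, both $\M_i^{(m+1)}$ and $F^*\M_i^{(m)}$ are supported on $\Lambda_i$. So $\phi$ respects the decomposition. By \ref{thm-frob}.2 the projectors extend uniquely to $\NN$. We conclude as in \ref{coro-level}, using \ref{support}.

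2) On a chart, the flatness of the changes of level \cite[3.5]{Be1} and a free resolution of $\M^{(m)}$ give
\[\Ext^i_{\Ddag}(\M,\NN)=\varinjlim_{m'\ge m}\Ext^i_{\widehat\D^{(m')}_{\X,\Q}}(\M^{(m')},\NN^{(m')}).\]
In the stated range each term is zero, by \ref{coro-level}.2.

3) Put $Z=\Lambda\cap\varpi^{-1}Y$. By \ref{support}, the object $\mu(\NN)$ on $T\setminus\varpi^{-1}Y$ glues with the zero object on $T\setminus\Lambda$. This gives a holonomic microlocal $F$-module on $T\setminus Z$. We apply \ref{thm-frob}.3, and then \ref{support} to compute the characteristic variety of the extension. Every extension with characteristic variety $\Lambda$ has the same restriction to $T\setminus Z$, which gives uniqueness.
\end{proof}

\section{Lagrangianity, and optimality of the bounds}

Let $\alpha_X=\sum\xi_i\,dt_i$ be the canonical form on $T$. As in \cite[\S3]{Car}, an irreducible cone of dimension $d$ is \emph{Lagrangian} if the restriction of $\alpha_X$ to it vanishes generically. Caro proves this property for the components of the characteristic variety of a log extendable overconvergent $F$-isocrystal. Proposition \ref{support} gives a criterion which applies to every holonomic module.

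We normalize multiplicities at level $0$ (see \cite[5.4]{Be3}). By Frobenius descent over $k$, the reduction of a lattice in $\NN^{(m)}$ is of the form $F^{m*}\overline\NN$, with $\overline\NN$ a coherent $\D^{(0)}_X$-module. The multiplicity of a component is the length of $\gr\overline\NN$ at its generic point.

\begin{prop}\label{lagr}
Let $\NN$ be a holonomic $F$-$\Ddag$-module. Let $\Lambda$ be a component of $\Car(\NN)$, of multiplicity $n$ and with function field $\kappa$. Then $n$ is divisible by the Schur index of the central simple algebra $\D^{(0)}_X\otimes_{\psi_0,\OO_T}\kappa$. If $n$ is prime to $p$, then $\Lambda$ is Lagrangian.
\end{prop}

\begin{proof}
We work on a chart. By \ref{support} and \eqref{Fpull}, the support of $\overline\NN$ over the center is the cone $\Car(\NN)$. Filter this $\OO_T$-module with quotients $\OO_T/\p$, for prime ideals $\p$. The primes of dimension $d$ which occur are homogeneous. So $\overline\NN$ and $\gr\overline\NN$ have the same length over the center at $\Lambda$. The center acts on $\gr\overline\NN$ through the Frobenius of $\OO_T$, hence this length is $p^dn$. The algebra $\D^{(0)}_X$ is Azumaya of degree $p^d$ over its center (see \cite[\S3]{GLQ}). A simple module over a central simple algebra of degree $p^d$ and index $i$ has dimension $p^di$. This gives the first assertion.

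If $n$ is prime to $p$, the algebra is therefore split. Let $\mathrm C$ be the Cartier operator and $Z^1_\kappa$ the group of closed forms. The group $\Omega^1_\kappa/(1-\mathrm C)Z^1_\kappa$ is isomorphic to the $p$-torsion of the Brauer group of $\kappa$ \cite[9.2]{GS}, and the class of our algebra corresponds to $\pm\alpha_X$ \cite[\S4]{OV}. So $\alpha_X=\omega-\mathrm C\omega$ in $\Omega^1_\kappa$, for some closed form $\omega$.

If $\Lambda$ lies in the zero section, there is nothing to prove. Otherwise we may assume that $u=\xi_1$ is non-zero in $\kappa$. Then $\kappa=\kappa_0(u)$, where $\kappa_0$ is the function field of $\mathbb P(\Lambda)$, and $\alpha_X=u\theta$ with $\theta\in\Omega^1_{\kappa_0}$. Expand $\omega$ at $u=\infty$ as $\sum_{i\le l}\omega_i$, with $\omega_i\in u^i(\Omega^1_{\kappa_0}\oplus\kappa_0\,du/u)$. Each $\omega_i$ is closed, and $\mathrm C\omega$ only has terms of degree $\le l/p$. Comparing leading terms, we find that $\omega_i=0$ for $i\ge2$, and then that $u\theta=\omega_1$. Hence $du\wedge\theta+u\,d\theta=0$, which forces $\theta=0$.
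\end{proof}

\begin{prop}\label{sharp}
Let $\X$ be the formal affine space of dimension $d\ge2$, and take $\Omega=T$. In Theorem \ref{thm-frob}, full faithfulness fails for some $Z$ of dimension $d-1$, and essential surjectivity fails for some $Z$ of dimension $d-2$. The same is true in Theorem \ref{thm-level} for $r=d$ and $m$ as in Section 3.
\end{prop}

\begin{proof}
Put $Y_i=V(t_i)$ and $\OO=\OO_{\X,\Q}$. The log extendable isocrystals $\OO_i=\OO({}^\dag Y_i)$ and $\OO_{12}=\OO({}^\dag(Y_1\cup Y_2))$ are holonomic $F$-$\Ddag$-modules. We have $\Car(\OO)=T^*_XX$ and $\Car(\OO_1/\OO)=T^*_{Y_1}X$ (see \cite[\S3]{Car}).

These two cones meet in a cone of dimension $d-1$. Outside it, the microlocalization of $0\to\OO\to\OO_1\to\OO_1/\OO\to0$ splits, by \ref{support}. The sequence itself does not split, because $\OO_1$ has no $t_1$-torsion. This gives the first example.

For the second, let $u\colon\NN_1=\OO_1\to\NN_2=\OO_{12}/\OO_2$ be the natural map. Laurent expansions show that its kernel is $\OO$. Its cokernel is supported on $Y_1\cap Y_2$. Put
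\[\Omega_1=T\setminus\varpi^{-1}(Y_1\cap Y_2),\qquad\Omega_2=T\setminus T^*_XX .\]
The complement $Z$ of $\Omega_1\cup\Omega_2$ has dimension $d-2$. The map $\mu(u)$ is an isomorphism on $\Omega_1\cap\Omega_2$. We use it to glue $\mu(\NN_1)|\Omega_1$ and $\mu(\NN_2)|\Omega_2$ into a holonomic object $\M$ on $T\setminus Z$. On this open set $\mu(u)$ factors through $\M$, and $0\to\mu(\OO)\to\M\to\mu(\NN_2)\to0$ is exact.

Suppose that $\M$ comes from a holonomic module $\NN$. By full faithfulness we get maps $a\colon\NN_1\to\NN$ and $b\colon\NN\to\NN_2$ with $ba=u$. The homology modules of the complex $0\to\OO\to\NN\to\NN_2\to0$ have characteristic varieties inside $Z$, so they vanish. As $\X$ is affine, the class of $1/t_1t_2$ lifts to a global section $g$ of $\NN$. Then there are global sections $f_1,f_2$ of $\OO$ with
\[t_1g=a(f_1),\qquad t_2g=a(1/t_1+f_2).\]
Computing $t_1t_2g$ in two ways gives $t_2f_1=1+t_1f_2$. This is impossible at $t_1=t_2=0$.

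At level $m$ we make the same construction with the modules $\Em\otimes\NN_i^{(m)}$. We reach the same contradictions after the flat extension of scalars to $\Ddag$.
\end{proof}

\begin{rem}
In the second example, $Z$ is not the whole part of the support lying above a closed subset of $X$. So the example does not show that the bound in \ref{coro-frob}.3 is optimal. For $F$-isocrystals, codimension two is enough by Shiho's purity theorem \cite{Shi}. We do not know whether $d-3$ can be replaced by $d-2$ in \ref{coro-frob}.3 for every holonomic module.
\end{rem}

\end{document}
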